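\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newcommand\BZ{{\mathbb Z}}
\newcommand\BR{{\mathbb R}}
\newcommand\BC{{\mathbb C}}
\newcommand\CB{{\mathcal B}}
\newcommand\bq{{\mathbf q}}
\newcommand\ba{{\mathbf a}}
\newcommand\bc{{\mathbf c}}
\newcommand\inv{^{-1}}
\DeclareMathOperator\Deg{Deg}
\DeclareMathOperator\cox{cox}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\IC{IC}
\title[Craven's formula]{Coxeter numbers and Craven's formula for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Craven has conjectured a formula for the degree in which a unipotent character
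occurs in the cohomology of the Deligne--Lusztig variety attached to a
$d$-split Levi subgroup and a fraction $\kappa/d$. We prove it for the linear,
unitary, symplectic and special orthogonal groups and every $\kappa/d$, and in
all types when $d\le2$. As a consequence we get the cohomology of the
Deligne--Lusztig varieties of all elliptic elements of minimal length in types
$B$ and $C$.
\end{abstract}
\maketitle

\subsection*{Introduction}
One step of this paper uses an idea from Michel's note \cite{Mic}. He observes that
Lusztig's Fourier transform commutes with parabolic restriction, and that it
respects the Coxeter number $a+A$, because this number is constant on
families. One can therefore argue along a tower of parabolic subgroups,
sorting the characters at each floor by their Coxeter number. In \cite{Mic}
this is applied to Euler characteristics. In our base case we apply it to the individual
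cohomology groups of Deligne--Lusztig varieties, where the Coxeter number
appears as a weight.

We first state Craven's conjecture. Let $G$ be a connected reductive group
over $\mathbb F_q$ with Frobenius endomorphism $F$, Weyl group $W$ and $N_G$
positive roots. For a unipotent character $\rho$ of $G^F$, let $a_\rho$ and
$A_\rho$ be the valuation and the degree of the polynomial $\Deg\rho$. The
{\em Coxeter number} of $\rho$ is $\cox_\rho=a_\rho+A_\rho$. For a polynomial
$f$ and $\nu>0$, let $\varphi_\nu(f)$ be the number of zeros of
$\theta\mapsto f(e^{2i\pi\theta})$ in $[0,\nu]$, with multiplicities, the two
endpoints counting for one half. Put $\varphi_0=0$ and
$$\pi_\nu(\rho)=\nu\cox_\rho+\varphi_\nu(\Deg\rho).$$
Let $\nu=\kappa/d\ge0$ be a fraction in lowest terms and $L$ a $d$-split Levi
subgroup. To the $\nu$-th power of the full twist relative to $L$ is attached
a Deligne--Lusztig variety $Y_\nu$, whose definition we recall below (see
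\cite{BM}, \cite{DM2}). It is smooth of dimension $l=2\nu(N_G-N_L)$ and
carries commuting actions of $G^F$ and $L^F$. These are the varieties of the
geometric form of Brou\'e's abelian defect group conjecture. All cohomology
has coefficients in $\overline{\mathbb Q}_\ell$.

\begin{theorem}\label{main}
Assume that $G^F$ is a general linear, general unitary, symplectic or special
orthogonal group, or that $G$ is arbitrary and $d\le2$. Let $\lambda$ and
$\rho$ be unipotent characters of $L^F$ and $G^F$. If $\rho$ occurs in
$H^i_c(Y_\nu)\otimes_{L^F}\lambda$, then
$$i=2l-\pi_\nu(\rho)+\pi_\nu(\lambda),$$
and the $\rho$-isotypic part is pure of weight
$2l-2\nu(\cox_\rho-\cox_\lambda)$.
\end{theorem}

By Poincar\'e duality, the degree in ordinary cohomology is
$\pi_\nu(\rho)-\pi_\nu(\lambda)$. For $d$-cuspidal $\lambda$ this is the
conjecture of \cite{Cr1}, \cite{Cr2}. (The convention at the endpoint $\nu$
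does not matter there, since $\Phi_d$ divides $\Deg\rho$ and $\Deg\lambda$ to
the same power when $\rho$ is in the series of $\lambda$; see \cite{BMM}.)

The degrees were known for Coxeter elements \cite{L1}, for powers of the full
twist \cite{BDR}, for $\mathrm{GL}_n(q)$ with $\kappa=1$ (\cite{Du1} together
with \cite{BDR}), and for a number of varieties of small rank or small length
(\cite{DMR}, \cite{DM1}, \cite{Du2}, \cite{Du3}). Recently Eteve \cite{Et}
proved the disjointness of the cohomology groups for roots of the full twist.
Disjointness says that a character occurs in a single degree; Theorem
\ref{main} says which one. We do not use \cite{Et}.

The proof has three parts.
\begin{itemize}
\item For $d\le2$ we combine a purity statement with Michel's observation on
the Fourier transform.
\item In a classical group, the variety for a Farey sum of two slopes sits in
a long exact sequence with the two varieties obtained by composing these
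slopes in either order.
\item In that sequence, the Coxeter numbers of the middle floor of the tower
keep the relevant terms apart. This determines the degrees by induction.
\end{itemize}

Two remarks should be made. First, the second part is special to classical
groups, and the conjecture remains open for exceptional groups with $d\ge3$.
Second, the long exact sequence is modelled on the commutation relation in the
skein algebra of the torus of Morton and Samuelson \cite{MS}; Gorsky and
Negu\c t \cite{GN} have lifted relations of this kind to the trace of the
affine Hecke category of type $A$.

\subsection*{Paths}
We describe varieties by paths, in the spirit of \cite[\S3]{DM1} and
\cite{HN}. Let $L$ be an $F$-stable Levi subgroup, $Z$ its connected center
and $V_L=X_*(Z)\otimes\BR$. The endomorphism $F$ acts on $V_L$ as $q\phi$,
with $\phi$ of finite order. The {\em walls} are the kernels of the roots
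which are not roots of $L$. Chambers correspond to parabolic subgroups with
Levi complement $L$.

A {\em path} is a piecewise $C^1$ map $z:\BR\to V_L$ with $z(t+1)=\phi z(t)$,
which crosses transversally any wall that it meets. If $z(t_0)$ is on no wall,
then $z$ visits on $[t_0,t_0+1]$ a {\em gallery} $P_0,\ldots,P_e=F(P_0)$. With
$U_i$ the unipotent radical of $P_i$, we put
$$Y(z)=\{(g_0U_0,\ldots,g_eU_e)\mid g_{i-1}\inv g_i\in U_{i-1}U_i,\
g_eU_e=F(g_0U_0)\}.$$
We use the following standard facts; see \cite{BR}, \cite{DMR} and \cite{DM2}.
\begin{itemize}
\item[(a)] The cohomology of $Y(z)$, with its weights, does not change when
$t_0$ is moved or when $z$ is deformed among paths. Indeed a cyclic shift of
the gallery is a universal homeomorphism, and replacing one step by a gallery
crossing no wall twice is an isomorphism.
\item[(b)] Let $L\subset M$, let $z_1$ be a path for $(G,M)$ and $z_2$ a path
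for $(M,L)$. For small $\epsilon>0$ the variety $Y(z_1+\epsilon z_2)$ has the
cohomology of $Y(z_1)\times_{M^F}Y(z_2)$.
\item[(c)] If $L$ is a torus, then $Y(z)/L^F$ is the variety of a positive
braid, and its Euler characteristic is $R_L^G(1)$. For any $L$, only unipotent
characters occur in $H^i_c(Y(z))\otimes_{L^F}\lambda$ when $\lambda$ is
unipotent.
\end{itemize}
The subgroup $L$ is $d$-split if and only if some $x\in V_L\otimes\BC$ on no
complexified wall satisfies $\phi x=e^{2i\pi\nu}x$. Then $Y_\nu$ is the
variety of the path $t\mapsto\mathrm{Re}(e^{2i\pi\nu t}x)$. The set of such
$x$ is connected, so by (a) the choice of $x$ does not matter.

Let $\gr_k$ denote the part of weight $k$. For unipotent $\rho$ and $\lambda$,
and $l=\dim Y(z)$, we put
$$H_{\rho\lambda}(z)=\sum_{i,k}\langle\rho,\gr_kH^i_c(Y(z))\otimes_{L^F}
\lambda\rangle\,\xi^{i-(k+l)/2}\eta^{(k-l)/2}.$$
These matrices have nonnegative coefficients, and they multiply in situation
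(b). Put $c_\rho=N_G-\cox_\rho$ and $c_\lambda=N_L-\cox_\lambda$. Theorem
\ref{main} says that for $Y_\nu$ the entry $H_{\rho\lambda}$ is an integer
multiple of
\begin{equation}\label{monomial}
\xi^{l/2-\varphi_\nu(\Deg\rho)+\varphi_\nu(\Deg\lambda)}\,
\eta^{\nu(c_\rho-c_\lambda)}.
\end{equation}

We call $A\to B\to C$ a {\em triangle} if $A,B,C$ are the Poincar\'e
polynomials of bigraded spaces in a long exact sequence, where the two maps
shown preserve the degrees and the connecting map has the degree of $\xi$. In
a given $\eta$-degree we then have $A=B$ if $C=0$, $A=\xi C$ if $B=0$, and
$B=C$ if $A=0$. The next lemma is a version with coefficients of the
construction in \cite[proof of 1.6]{DL}.

\begin{lemma}\label{skein}
Let $\alpha$ be a root, with reflection $s$. Assume that the roots vanishing on
its wall are $\pm\alpha$ and those of $L$, and that the root subgroups
$U_{\pm\alpha}$ centralize $[L,L]$. Let $z_-$ have gallery
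$(P_0,\ldots,P_e)$, with $P_0$ adjacent to this wall, and put $P'={}^sP_0$.
Let $z_+$ have gallery $(P_0,P',P_0,\ldots,P_e)$. Let $z_0$ have gallery
$(P',P_0,\ldots,P_e)$, for the twist $L'$ of $L$ in which $\phi$ is replaced by
$\phi s$. Then there is a triangle
$$\xi^{1/2}(\eta^{1/2}+\eta^{-1/2})H_{\rho\lambda}(z_0)\to
H_{\rho\lambda}(z_+)\to H_{\rho\lambda}(z_-).$$
\end{lemma}
\begin{proof}
Unipotent characters factor through $(L/Z)^F$, which is the same group for $L$
and $L'$. We may thus replace $U_i$ by $ZU_i$ in the definitions. Call
$\overline Y_\pm$ and $\overline Y_0$ the resulting varieties, and let
$g,g',g''$ be the first three coordinates on $\overline Y_+$. The coroot
$\alpha^\vee$ takes its values in $Z$, so
$ZU_0U'U_0=ZU_0\sqcup ZU_0\dot sU_0$.

The closed subvariety where $g\inv g''\in ZU_0$ is an affine line bundle over
$\overline Y_-$. On its complement, replacing $(g,g')$ by $g\dot s$ gives a map
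to $\overline Y_0$ whose fibers are projective lines minus two points. This is
the $\mathbb G_m$-torsor associated with the character $\alpha$ of $P_0$. It
becomes trivial on the finite covering $Y(z_0)$, so its Chern class vanishes,
and its cohomology is the tensor product of $H^*_c(\overline Y_0)$ and
$H^*_c(\mathbb G_m)$. The lemma is the long exact sequence of this
decomposition, since $\dim Y(z_\pm)=\dim Y(z_0)\pm1$.
\end{proof}

\subsection*{Fourier transform}
In this section $G$ is arbitrary. Let $\CB$ be its flag variety. We use mixed
$G$-equivariant complexes on $\CB\times\CB$, with their convolution $*$.
Perversity is measured on the fibers $\{B\}\times\CB$. Let $\IC_w$ be the
simple perverse sheaf of weight $0$ attached to $w\in W$. Let $\Delta_w$ be the
extension by zero of the constant sheaf, unshifted, on the orbit of $w$, and
put $\Delta=\Delta_{w_0}$. The classes of $\IC_w$ and $\Delta_w$ in the Hecke
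algebra with parameter $\bq$ are $C'_w$ and $T_w$. We put
$\ch K=R\Gamma(\CB,(1,F)^*K)$. By \cite[Theorem 3.8]{L2} and linearity,
\begin{equation}\label{lefschetz}
\sum_{i,k}(-1)^i\langle\rho,\gr_kH^i(\ch K)\rangle\bq^{k/2}=
\sum_\chi\langle\rho,R_\chi\rangle\chi_\bq([K]F).
\end{equation}
Here $\chi$ runs over the $F$-stable irreducible characters of $W$, each with
a chosen extension, and the $\langle\rho,R_\chi\rangle$ are the Fourier
coefficients. They vanish unless $\rho$ and $\chi$ are in the same family, and
then $\cox_\rho=\cox_\chi$. Recall also that $T_{w_0}^2$ acts on $\chi_\bq$ by
$\bq^{2N_G-\cox_\chi}$.

\begin{lemma}\label{purity}
For $m\ge0$ and $w\in W$, the $\rho$-part of the complex
$\ch(\IC_w*\Delta^m)$ is pure of weight $-ma_\rho$. It is nonzero for some $w$.
\end{lemma}
\begin{proof}
We first show that it is pure, of a weight independent of $w$. Having weights
$\le0$ in cohomology with compact support is preserved and detected by
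pull-back to a torsor under a connected solvable group. For $\mathbb G_a$ this
is clear. For $\mathbb G_m$ it follows from the Gysin sequence, since the
Euler class is nilpotent and preserves the difference between weight and
degree.

Put $K=\IC_w*\Delta^m$ and $K'=\IC_{w'}*\Delta^{-m}$, and view them as
complexes on $G$. We pull back $\ch K\otimes_{G^F}\ch K'$ to
$G^F\backslash(G\times G)$. This variety is isomorphic to $G\times G$ by
$(g_1,g_2)\mapsto(h,g)=(g_1\inv F(g_1),g_1\inv g_2)$, and the complex becomes
$K(h)\otimes K'(g\inv hF(g))$. Fix $g\in BvB$ and integrate over $h$. Up to a
torsor as above, we get the stalk at $(B,gB)$ of $K*\Delta_{F(v)}*{}^tK'$,
where ${}^t$ exchanges the two flags. By the braid relations this complex is
$\IC_w*\Delta_{v'}*{}^t\!\IC_{w'}$, with $v'=w_0^mF(v)w_0^m$, so it has
weights $\le0$. Hence $\ch K\otimes_{G^F}\ch K'$ has weights $\le0$.

Since Lang's map is smooth, $\ch K'$ is dual to $\ch(\IC_{w'}*\Delta^m)$, up to
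a shift and twist of total weight $0$. So the value of $k-i$ on any class of
type $\rho$ in $\gr_kH^i\ch(\IC_w*\Delta^m)$ is at most its value on any such
class for $w'$. By symmetry it is constant.

To compute it, let $\bc$ be the two-sided cell whose module, in the basis
$C'_w$, affords the family of $\rho$. Lusztig's $\ba$-function equals
$\ba=N_G-A_\rho$ on $\bc$. By (\ref{lefschetz}) and the purity of $\ch\IC_w$,
its $\rho$-part vanishes for $w$ in a lower cell, and is nonzero for some
$w\in\bc$. We may thus work modulo the ideal generated by the lower cells.

For $w\in\bc$, the complex $M=\IC_w*\Delta[N_G]$ then lies in perverse degree
$\ba$. This is due to \cite{BFO}, and is also the basis of \cite{BDR}; here is
a short argument. Convolution with an $\IC_v$ moves degrees in $\bc$ by at most
$\ba$, so $M$ lies in degrees $\le\ba$. If its lowest degree is $i$, then
$M*\IC_v$ is nonzero in degree $i-\ba$ for a suitable Duflo involution $v$.
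But $M*\IC_v$ lies in degrees $\ge0$. Indeed $\IC_w$ and $\IC_v$ are extensions
of costandard objects placed in degrees $\ge0$, convolution with $\Delta[N_G]$
turns costandard objects into standard ones, and the convolution of a standard
and a costandard object is perverse.

Finally, by \cite{Ma} and \cite{L3} there is a permutation $w\mapsto w^*$ of
$\bc$ such that $C'_wT_{w_0}\equiv\pm\bq^{N_G-\cox_\rho/2}C'_{w^*}$ modulo lower
cells. So $\IC_w*\Delta$ is a twist of $\IC_{w^*}$ of weight
$2N_G-\cox_\rho$, placed in degree $2N_G-A_\rho$. The difference is $-a_\rho$.
Iterating $m$ times gives the lemma.
\end{proof}

\begin{proposition}\label{half}
Theorem \ref{main} holds when $\nu=m/2$ with $m$ an integer.
\end{proposition}
\begin{proof}
We can take $x$ real, so that the gallery alternates between two opposite
parabolic subgroups. We identify $L$ with a standard Levi subgroup $L_I$, with
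the Frobenius $F_L$ defined by the braid $\mathbf w_I^{-m}\mathbf w_0^m$, where
$w_I$ is the longest element of $W_I$. Transitivity gives, for $w\in W_I$,
$$\ch_G(\IC_w*\Delta^m)\simeq
R\Gamma_c(Y_\nu)\otimes_{L^F}\ch_L(\IC_w*\Delta_{w_I}^m).$$
By Lemma \ref{purity} for $G$ and $L$, if $\rho$ occurs in
$\gr_kH^i_c(Y_\nu)\otimes_{L^F}\lambda$ then
\begin{equation}\label{excess}
i-k=m(a_\rho-a_\lambda).
\end{equation}

We find $k$ by the method of \cite{Mic}. The element
$\Theta=T_{w_I}^{-m}T_{w_0}^mF$ acts on the Hecke algebra of $W_I$ as $F_L$. For
$h$ in this algebra we thus have
$\chi_\bq(h\Theta)=\sum_\psi\theta_{\chi\psi}\psi_\bq(hF_L)$, where $\psi$ runs
over the $F_L$-stable irreducible characters of $W_I$ and $\theta_{\chi\psi}$
is the trace of $\Theta$ on the multiplicity space. For sufficiently divisible
$j$ we have $\Theta^{2j}=(T_{w_I}^{-2}T_{w_0}^2)^{mj}$. So $\theta_{\chi\psi}$
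is a constant multiple of $\bq^{l-\nu(\cox_\chi-\cox_\psi)}$. Put
$$E_{\rho\lambda}=\sum_{i,k}(-1)^i\langle\rho,\gr_kH^i_c(Y_\nu)
\otimes_{L^F}\lambda\rangle\bq^{k/2}.$$
By (\ref{lefschetz}) and the linear independence of the $\psi_\bq$ we get
$$\sum_\lambda E_{\rho\lambda}\langle\lambda,R_\psi\rangle=
\sum_\chi\langle\rho,R_\chi\rangle\theta_{\chi\psi}.$$
Since the Fourier transform respects Coxeter numbers, the right side is a
constant multiple of $\bq^{l-\nu(\cox_\rho-\cox_\psi)}$.

Fix a family of $L^F$, and consider the coefficient of any other power of $\bq$
in $\sum E_{\rho\lambda}\lambda$, summed over this family. It is orthogonal to
all uniform functions, in particular to the regular character. By
(\ref{excess}) it is a character up to sign. It is therefore zero. So
$k=2l-m(\cox_\rho-\cox_\lambda)$ and $i=2l-m(A_\rho-A_\lambda)$. This is the
assertion: $\pi_{m/2}(\rho)=mA_\rho$, because the nonzero roots of the real
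polynomial $\Deg\rho$ lie on the unit circle.
\end{proof}

\subsection*{Symbols}
From now on $G=G_n$ is a classical group of rank $n$, as in Theorem
\ref{main}. We define a lattice $\Lambda\subset\BZ^2$, of index $\iota$, by
$$\Lambda=\begin{cases}
\{(h,k)\mid k\text{ even}\}&\text{for linear groups,}\\
\{(h,k)\mid k\equiv h\bmod2\}&\text{for unitary groups,}\\
\BZ^2&\text{in types $B$, $C$, $D$.}\end{cases}$$
A {\em site} is an element $(h,k)$ of $\Lambda/\BZ(0,2)$. Its {\em column} is
$h$ and its {\em row} is $k\bmod2$. A unipotent character defines a set $X$ of
sites, called {\em beads}; the other sites are {\em holes}. For a partition
$(\mu_j)$ the beads are in the columns $\mu_j-j$. For a symbol $(S_0,S_1)$ the
beads of row $k$ are in the columns $S_k\cup\BZ_{<0}$, translated by
$-\lfloor(|S_0|+|S_1|)/2\rfloor$. In that case the set $\overline X$ obtained
by exchanging the rows defines the same character, and a column with exactly
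one bead is called {\em single}. In type $D$ and positive rank, a set with
$X=\overline X$ belongs to two characters.

By a {\em vector} we mean a primitive element $u=(r,m)$ of $\Lambda$ with $r>0$
and $m\ge0$. Its {\em slope} is $\nu=m/2r$, and every rational $\nu\ge0$ is the
slope of one vector. Let $T_u$ be the torus of order $q^r-(-1)^m$ attached to a
signed $r$-cycle. Then $T_u\times G_n$ is a $d$-split Levi subgroup of
$G_{n+r}$; in type $D$ the two rational forms are exchanged when $m$ is odd. We
write $H^u_{\rho\lambda}$ for the matrix of the corresponding variety $Y_\nu$.
(In type $D$ with $n=0$ there may be two classes of such subgroups. They are
exchanged by the graph automorphism, so our statements hold for both or for
neither.)

A {\em $u$-move} replaces a bead $p$ by a hole $p+u$. We use the following
known facts; see \cite[\S\S4.3, 4.4 and 4.6]{GM}.
\begin{itemize}
\item[(d)] Up to a constant and a power of $q$, we have
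$\Deg\rho=|G^F|/\prod(q^h-(-1)^k)$. The product is over the pairs of a bead $p$
and a hole $p'$ with $p-p'=(h,k)$ and $h>0$.
\item[(e)] Put $B_\rho=\sum_{(h,k)\in X}T^h$. There is a constant $i_0$,
depending only on the type, such that $B_\rho-B_\lambda=T^{i+r}-T^i$ implies
$\nu(c_\rho-c_\lambda)=m(i+i_0+r/2)/\iota$. Indeed $B_\rho$ determines
$c_\rho$, which is the scalar by which the sum of the reflections acts on the
characters of $W$ in the family, and this scalar is given by contents.
\item[(f)] (Asai) The constituents of
${}^*R^{G_{n+r}}_{T_u\times G_n}\rho$ are the $\lambda$ from which $\rho$ is
obtained by a $u$-move. They occur with multiplicity $\pm1$.
\end{itemize}

We first rewrite the exponent of $\xi$ in (\ref{monomial}). Let
$\sigma(t)=t-\lfloor t\rfloor-1/2$ for $t\notin\BZ$, and $\sigma(t)=0$ for
$t\in\BZ$. For a site $y=(h,k)$, put $g_u(y)=0$ if $h\le0$, and
$$g_u(y)=\varphi_\nu(q^h-(-1)^k)=\nu h-\sigma(\nu h-k/2)\quad\text{if }h>0.$$
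For $\nu>0$ this counts the lifts of $y$ to $\Lambda$ with slope in $[0,\nu]$,
the endpoints counting for one half. Put $\gamma_u(y)=g_u(y)-g_u(y-u)$. Since
$\sigma$ is odd and periodic, we have $\gamma_u(y)+\gamma_u(u-y)=m/2$. In
particular $\gamma_u(y)=0$ for $h\le0$, and $\gamma_u(y)=m/2$ for $h\ge r$. For
any site $p$ we can thus define
$$\tau_u(X,p)=\sum_{y\in X}\gamma_u(y-p)+\sum_{y\notin X}(m/2-\gamma_u(y-p)).$$

\begin{lemma}\label{tau}
\begin{itemize}
\item[(i)] If $\rho$ is obtained from $\lambda$, with beads $X$, by the $u$-move
at $p$, then the exponent of $\xi$ in (\ref{monomial}) is $\tau_u(X,p)$.
\item[(ii)] Let the vectors $u,v$ form a basis of $\Lambda$, and let $p\in X$
and $p+u+v\notin X$. The $(u+v)$-move at $p$ factors into the $u$-move at $p$
and the $v$-move at $p+u$, in this order if $p+u\notin X$ and in the other
order if $p+u\in X$. The sum of their exponents is $\tau_{u+v}(X,p)+1/2$ if the
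vector of smaller slope is used first, and $\tau_{u+v}(X,p)-1/2$ otherwise.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Apply the formula for $g_u$ to the factors of $|G_{n+r}^F|/|G_n^F|$. The
arguments of $\sigma$ run over $\frac1r\BZ/\BZ$, apart from two equal terms
which cancel in type $D$ when $n>0$. Their contribution is thus zero, and
$\varphi_\nu$ takes the value $\nu(N_G-N_L+r)=l/2+m/2$ on this quotient. So the
exponent is the change of $\sum g_u(p'-p'')$, summed over beads $p'$ and holes
$p''$, minus $m/2$. The new pair $(p+u,p)$ contributes $m/2$. Any other bead
$y$ contributes $\gamma_u(y-p)$, and any other hole $y$ contributes
$\gamma_u(p+u-y)$. The terms $y=p$ and $y=p+u$ of $\tau_u$ are zero, whence
(i).

(ii) Write $u=(r_u,m_u)$ and $v=(r_v,m_v)$. The first move takes place in a
region where the function $\gamma$ of the second move is constant. So in both
cases the sum of the exponents is $\tau_u(X,p)+\tau_v(X,p+u)$. Put
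$\delta(y)=\gamma_u(y)+\gamma_v(y-u)-\gamma_{u+v}(y)$. The sum then equals
$$\tau_{u+v}(X,p)+\sum_{y\in X}\delta(y-p)-\sum_{y\notin X}\delta(y-p).$$
We have $\delta(y)=0$ for $h\le0$ and for $h\ge r_u+r_v$. For $0<h\le r_u$ we
have $\delta(y)=g_u(y)-g_{u+v}(y)$, which up to sign counts the lifts of $y$ in
the cone spanned by $u$ and $u+v$. These two vectors form a basis, so the only
possible lift is $u$, which is on the boundary. For $r_u<h<r_u+r_v$ we have
$\delta(y)=g_{u+v}(y')-g_v(y')$ with $y'=u+v-y$, and this is zero for the same
reason. So $\delta$ is supported at $u$. Its value there is $-1/2$ if $u$ has
the smaller slope, and $1/2$ otherwise. This gives (ii).
\end{proof}

The next lemma starts the induction. An argument is needed because $Y_\nu$ is
not an ordinary Lusztig variety of $G$ when $\nu>1/2$.

\begin{lemma}\label{base}
If $u$ has slope in $\frac12\BZ$, then $H^u_{\rho\lambda}$ is the monomial
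(\ref{monomial}) when $\rho$ is obtained from $\lambda$ by a $u$-move, and is
zero otherwise.
\end{lemma}
\begin{proof}
Fix $\rho$ and a family of $L^F$. Let $\theta$ be the sum over this family of
the $E_{\rho\lambda}\lambda$, taken at $\bq=1$. By Proposition \ref{half},
$\pm\theta$ is a character whose multiplicities are the coefficients of the
$H^u_{\rho\lambda}$. Let $\theta'$ be the component of ${}^*R_L^G\rho$ on the
family. By (f) it suffices to show that $\theta=\theta'$. By (b) and (c) they
have the same uniform projection, which settles the families with one element.

For the other families we have $\iota=r=1$. Let $\Sigma$ be the set of single
columns. A character of the family is given by the subset $M\subset\Sigma$ of
those whose bead is in row $0$, up to complement. By
\cite[4.5, 4.6, 4.18 and 4.23]{L2} its Fourier coefficients are, up to nonzero
factors independent of $M$, the numbers
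$$\varepsilon_M(E)=(-1)^{|M\cap E|+|M\cap E_0|}.$$
Here $E$ runs over the subsets of $\Sigma$ with $\lfloor|\Sigma|/2\rfloor$
elements, and $E_0$ consists of the second, fourth, \dots\ elements of
$\Sigma$. Exchanging an element of $E$ with one outside $E$ shows that
$\varepsilon_M$ determines $M$ up to complement.

By (f), $\theta'$ has at most two constituents. If there are two, their sets
$M_1$ and $M_2$ differ by a pair $J$ of adjacent columns. Their signs are
equal: otherwise evaluation at $E_0$ gives $\theta=0$, whereas
$\varepsilon_{M_1}\ne\varepsilon_{M_2}$. Evaluation at $E_0$ now shows that
$\theta$ and $\theta'$ have the same sign and the same number of constituents,
counted with multiplicity. We are done if this number is at most one.

If it is two, let $M$ belong to a constituent of $\theta$. When $|E\cap J|=1$
we have $\varepsilon_{M_1}(E)=\varepsilon_{M_2}(E)$, which forces
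$\varepsilon_M(E)=\varepsilon_{M_1}(E)$. Exchanges inside $J$ and inside
$\Sigma-J$ show that on each of these two sets $M$ agrees with $M_1$ or with
its complement. So $M$ is $M_1$ or $M_2$ up to complement. Both occur, since
$\varepsilon_{M_1}\ne\varepsilon_{M_2}$.
\end{proof}

\subsection*{Farey triangles}
A {\em Farey pair} is a basis $(u,v)$ of $\Lambda$ formed of vectors, with $u$
of smaller slope; thus $r_um_v-m_ur_v=\iota$. The vectors of slopes $j/2$ and
$(j+1)/2$ form a Farey pair. By Euclid's algorithm, every vector of slope
outside $\frac12\BZ$ is therefore the sum of a Farey pair.

\begin{proposition}\label{farey}
For a Farey pair $(u,v)$ there is a triangle
$$\xi^{1/2}(\eta^{1/2}+\eta^{-1/2})H^{u+v}_{\rho\lambda}\to
\sum_\mu H^v_{\rho\mu}H^u_{\mu\lambda}\to\sum_\mu H^u_{\rho\mu}H^v_{\mu\lambda}.$$
\end{proposition}
\begin{proof}
We describe a path by its {\em strands}, the values on it of the weights of the
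natural module. The weights coming from $G_n$ will have value $0$.
Transversality holds if the other strands meet each other and $0$
transversally. The path defining $H^u$ can be taken with strands
$\cos\pi\theta(t)$, where the graph of $\theta$ runs over the
$\Lambda$-translates of the line $\BR u$, modulo $(0,2)$. Note that if $\theta$
and $\theta'$ have positive derivatives and are nowhere congruent modulo $2$,
then $\cos\pi\theta$ and $\cos\pi\theta'$ meet transversally.

For $L=T_u\times T_v\times G_n$ and $a>0$, let $z_a$ consist of the strands for
$u$ and of $a$ times the strands for $v$. By (b), $H(z_a)$ is the middle term
of the triangle for large $a$, and the last term for small $a$. We look for the
values of $a$ where transversality fails.

A translate of $\BR u$ and a translate of $\BR v$ meet in a point of $\Lambda$.
So up to translation and sign, the difference of two such strands is
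$$f_a(t)=\cos2\pi\nu_ut-a\cos2\pi\nu_vt,$$
where $\nu_u<\nu_v$ are the slopes. Put $t_1=1/(\nu_v-\nu_u)$. The lines
$\BR u+(0,2)$ and $\BR v$ meet at $t=t_1$, so $2\nu_ut_1\in\BZ$ and
$f_a(t+t_1)=\pm f_a(t)$. The number of zeros of $f_a$ modulo $t_1$ is
$2\nu_ut_1$ for small $a$, and is larger by $2$ for large $a$.

At a multiple zero the two cosines are nonzero. Otherwise the two sines would
be equal, so that $t\in\BZ t_1$, where the cosines are $\pm1$. At such a zero
$$f_a''=4\pi^2(\nu_v^2-\nu_u^2)\,a\cos2\pi\nu_vt\quad\text{and}\quad
\partial f_a/\partial a=-\cos2\pi\nu_vt$$
have opposite signs, so two zeros are created as $a$ increases. There is
therefore exactly one multiple zero modulo $t_1$, namely $t=0$ for $a=1$.

Hence $z_a$ is a path for $a\ne1$, and $z_1$ has one tangency in each period, at
$t=0$. The wall concerned is that of the difference $\alpha$ of the two weights
whose lines pass through the origin. This root satisfies the hypotheses of
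Lemma \ref{skein}. After a small perturbation of the other strands, $z_1(0)$ is
on no other wall. The galleries of $z_{1\pm\epsilon}$ are then those of $z_\pm$
in that lemma.

The gallery of $z_0$ is obtained by exchanging the two strands at each
tangency. This turns the lines into the $\Lambda$-translates of the staircase
with steps $u,v,u,v,\ldots$, so $L'=T_{u+v}\times G_n$. We deform the staircase
linearly to the line $\BR(u+v)$, and its translates likewise. The translates
are weakly ordered at the start and strictly ordered at the end. So as soon as
the deformation begins they are disjoint and have positive derivatives, and we
have a family of paths. Near a former tangency the two strands cross once,
where the increasing function $\theta+\theta'$ passes through an even integer.
By (a), $H(z_0)=H^{u+v}$.
\end{proof}

\subsection*{Towers}
The terms on the right in Proposition \ref{farey} are indexed by the floors
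$\mu$ of towers $\lambda,\mu,\rho$. We call a {\em chain} such a tower,
together with the order in which $u$ and $v$ are used, when its contribution is
nonzero. We first use only Coxeter numbers.

\begin{proposition}\label{columns}
If $u=(r,m)$ is a vector and $H^u_{\rho\lambda}\ne0$, then
$B_\rho-B_\lambda=T^{i+r}-T^i$ for some $i$, and $H^u_{\rho\lambda}$ is
homogeneous in $\eta$ of degree $\nu(c_\rho-c_\lambda)$.
\end{proposition}
\begin{proof}
By Lemma \ref{base} and induction, it suffices to pass from a Farey pair
$(u,v)$ to $u+v=(r,m)$. In a chain, the $u$-step starts in some column $i$ and
the $v$-step in some column $j$, with
\begin{equation}\label{B}
B_\rho-B_\lambda=T^i(T^{r_u}-1)+T^j(T^{r_v}-1).
\end{equation}
By (e) the $\eta$-degree of the chain is
$(m_u(i+i_0+r_u/2)+m_v(j+i_0+r_v/2))/\iota$.

If $H^{u+v}_{\rho\lambda}\ne0$, the triangle provides two chains whose
$\eta$-degrees differ by exactly $1$. Let their columns be $(i,j)$ and
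$(i',j')$, with $i<i'$. From (\ref{B}) we get
$$T^i(T^{i'-i}-1)(T^{r_u}-1)=T^{j'}(T^{j-j'}-1)(T^{r_v}-1).$$
So $j>j'=i$ and $\{i'-i,r_u\}=\{j-i,r_v\}$. If $r_u\ne r_v$ this gives
$j=i+r_u$. If $r_u=r_v$ it gives $i'=j$; the $\eta$-degrees then differ by
$(j-i)/r_u$, and again $j=i+r_u$. Hence $B_\rho-B_\lambda=T^{i+r}-T^i$.

Now (\ref{B}) has exactly two solutions, $(i,i+r_u)$ and $(i+r_v,i)$. Since
$r_um_v-m_ur_v=\iota$, their $\eta$-degrees are
$m(i+i_0+r/2)/\iota\pm1/2$. These are the only $\eta$-degrees which can occur
in $(\eta^{1/2}+\eta^{-1/2})H^{u+v}_{\rho\lambda}$, and the proposition
follows.
\end{proof}

\begin{proposition}\label{moves}
For every vector $u$, the entry $H^u_{\rho\lambda}$ is nonzero if and only if
$\rho$ is obtained from $\lambda$ by a $u$-move. It is then a multiple of
(\ref{monomial}), and it equals (\ref{monomial}) outside type $D$.
\end{proposition}
\begin{proof}
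Again we pass from a Farey pair $(u,v)$ to $u+v=(r,m)$. By Proposition
\ref{columns} we may assume that $B_\rho-B_\lambda=T^{i+r}-T^i$. Chains are of
two {\em kinds}, according as their middle column is $i+r_u$, reached by $u$,
or $i+r_v$, reached by $v$. The two kinds have different $\eta$-degrees, and
each of these two degrees of the triangle contains a full copy of
$H^{u+v}_{\rho\lambda}$.

Fix a set of beads $X$ for $\lambda$. By induction, a chain lifts to a sequence
of two moves starting from $X$. We call such a sequence {\em straight} if its
two moves use the same site of the middle column, so that it composes to a
$(u+v)$-move. Otherwise we call it {\em crossed}. Then $\iota=1$, the middle
column is single, and its bead changes row. Crossed sequences of different
kinds have different ends, since $u$ and $v$ are different sites when
$\iota=1$.

Suppose first that $\rho$ has the set of beads $X'$ obtained by the
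$(u+v)$-move at $p$. A crossed sequence leading to $\rho$ does not end at $X'$,
so it ends at $\overline{X'}$. Hence there is a kind for which all sequences
leading to $\rho$ are straight. Such a sequence comes from the move at $p$, or
from the move at the other site of column $i$. In the latter case
$X=\overline X$, and it is the mirror image of the former. So the chains of
this kind all come from the factorization in Lemma \ref{tau}(ii), applied to
$(u,v)$ or to $(v,u)$. There is at least one, there is exactly one outside type
$D$, and they all lie in the same term of the triangle.

If they lie in the middle term, then $u$ is used first, their $\xi$-degree is
$\tau_{u+v}(X,p)+1/2$, and we use the rule $A=B$. If they lie in the last term,
their $\xi$-degree is $\tau_{u+v}(X,p)-1/2$, and we use the rule $A=\xi C$. In
both cases $H^{u+v}_{\rho\lambda}$ is nonzero of $\xi$-degree
$\tau_{u+v}(X,p)$, as required by Lemma \ref{tau}(i). Outside type $D$ its
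coefficient is $1$.

Suppose now that $H^{u+v}_{\rho\lambda}\ne0$ although $\rho$ is not obtained by
a $(u+v)$-move. We call such a pair $(\lambda,\rho)$ {\em bad}. There are then
crossed sequences of both kinds, and their ends must be mirror images of each
other. This has two consequences. First, $\rho$ has no single column outside
$[i,i+r]$, since the two ends agree there. Second, $r_u\ne r_v$, since otherwise
they agree in the single middle column. So $i+r_u$ and $i+r_v$ are distinct
single columns. We {\em mark} their beads. The marked beads lie in the same row
for exactly one of $\lambda$ and $\rho$.

Assume that $r_v>r_u$; the other case is symmetric. Let $j$ be the last column
among $i+r_v,i+2r_v,\ldots$ which contains a bead of $\rho$. We have
$j\ne i+r$, since $r_v$ does not divide $r_u$. Let $\rho'$ be obtained from
$\rho$ by a $v$-move from column $j$. It has the single column $j+r_v>i+r$.
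Moreover
$$B_{\rho'}-B_\lambda=T^{i+r}-T^i+T^{j+r_v}-T^j$$
has no cancellation, so $H^{u+2v}_{\rho'\lambda}=0$ by Proposition
\ref{columns}. The triangle for the Farey pair $(u+v,v)$ then shows that
$$\sum_{\lambda'}H^{u+v}_{\rho'\lambda'}H^v_{\lambda'\lambda}=
\sum_\mu H^v_{\rho'\mu}H^{u+v}_{\mu\lambda},$$
and the right side is nonzero because of the term $\mu=\rho$. Take $\lambda'$
with a nonzero term on the left. Since $r\ne r_v$, the two steps start in the
same columns as before. So $\lambda'$ is obtained from $\lambda$ by a $v$-move
from column $j$, and $B_{\rho'}-B_{\lambda'}=T^{i+r}-T^i$.

Follow the marked beads through these two $v$-moves. They stay in single
columns other than $i$ and $i+r$, and they still lie in the same row for exactly
one of $\lambda'$ and $\rho'$. So $(\lambda',\rho')$ is bad. But $\rho'$ has a
single column outside $[i,i+r]$, a contradiction.
\end{proof}

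\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{half} we may assume that $G$ is classical. Let $u=(r,m)$ be
the vector of slope $\nu$. We have $L=L_1\times G_n$, where $L_1^F$ is a product
of linear groups over $\mathbb F_{q^r}$ if $m$ is even, and of unitary groups
over $\mathbb F_{q^r}$ if $m$ is odd. The group $L_1$ has a maximal torus
$S=T_u^k$, and $L_0=S\times G_n$ is $d$-split.

The monomials (\ref{monomial}) multiply along a tower of $d$-split Levi
subgroups. So the theorem holds for $(G,L_0)$, by (b) and Proposition
\ref{moves} applied $k$ times. It also holds for $(L,L_0)$. Indeed, by
restriction of scalars each factor of $L_1$ contributes the variety of slope
$r\nu=m/2$ of a group over $\mathbb F_{q^r}$, to which Proposition \ref{half}
applies; and replacing $q$ by $q^r$ in the degrees changes $\nu$ into $r\nu$ in
(\ref{monomial}).

Every unipotent character of $L_1^F$ occurs in $R_S^{L_1}(1)$. So for any
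$\lambda$ there is a unipotent character $\lambda_0$ of $L_0^F$ with
$H_{\lambda\lambda_0}\ne0$. In
$H_{\rho\lambda_0}=\sum_\lambda H_{\rho\lambda}H_{\lambda\lambda_0}$ all
coefficients are nonnegative. Hence $H_{\rho\lambda}$ is a multiple of
(\ref{monomial}).
\end{proof}

For example, take $G^F=\mathrm{Sp}_6(q)$, $\nu=1/3$ and $L$ a torus of order
$q^3-1$. The variety $Y_\nu/L^F$ has dimension $6$. Its ordinary cohomology
consists of the principal series characters with bipartitions $(3,-)$,
$(21,-)$, $(1^3,-)$, $(-,3)$, $(-,21)$, $(-,1^3)$, in degrees $0,3,6,4,5,6$.

Since Proposition \ref{moves} allows any $\lambda$, we can also compose
different slopes. This gives a graded Murnaghan--Nakayama rule.

\begin{corollary}
Let $G^F$ be $\mathrm{Sp}_{2n}(q)$ or $\mathrm{SO}_{2n+1}(q)$. Let $w$ have
minimal length in the class with negative cycles of lengths
$r_1\le\cdots\le r_k$, where $\sum r_j=n$. Then
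$$\sum_i\langle\rho,H^i(X(w))\rangle t^i=
\sum\prod_{j=1}^kt^{\pi_{1/2r_j}(\rho_j)-\pi_{1/2r_j}(\rho_{j-1})}.$$
The sum on the right is over the sequences $\rho_0,\ldots,\rho_k=\rho$, where
$\rho_0$ has rank $0$ and $\rho_j$ is obtained from $\rho_{j-1}$ by adding an
$r_j$-cohook.
\end{corollary}
\begin{proof}
Compose by (b) the paths of the vectors $(r_1,1),\ldots,(r_k,1)$, starting from
$G_0$. We get a positive braid which maps to the given class and has length
$\sum_j(r_j+2r_1+\cdots+2r_{j-1})$. This is the minimal length in the class
\cite[\S3.4]{GP}. All elements of minimal length in an elliptic class are
related by cyclic shifts \cite[3.2.7]{GP}, so their varieties have the same
cohomology. An $(r,1)$-move adds an $r$-cohook, and we conclude by Proposition
\ref{moves} and Poincar\'e duality.
\end{proof}

Lemma \ref{skein} and Proposition \ref{half} hold in all types. What we lack for
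exceptional groups is a deformation with a single tangency.

\begin{question}
Is there a substitute for Proposition \ref{farey} in exceptional groups, with
several tangencies, in which Coxeter numbers still keep the relevant terms
apart?
\end{question}

\end{document}
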